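\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Normal diffusion in a polyhedral Lorentz gas]{Brownian motion from rotations of the 2-torus and normal diffusion in a polyhedral Lorentz gas}
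\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A50, 37C83, 60F17; Secondary: 11K50.}
\keywords{rotation, step cocycle, central limit theorem, invariance principle, fourth moment, periodic polyhedral billiard}

\begin{document}

\begin{abstract}
Divide $\R^3$ into cubic rooms and make every wall a copy of one checkerboard of windows and flat mirrors. For almost every checkerboard with a large odd number of rows and columns, and for almost every direction, we show that the billiard trajectory converges under diffusive scaling to a non-degenerate three-dimensional Brownian motion. The billiard is periodic, rational and of zero entropy. The result is deduced from Donsker's invariance principle, along the full sequence of times, for two-point extensions of almost every rotation of the 2-torus by step functions.
\end{abstract}

\maketitle
\tableofcontents

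\section*{\bf Introduction}

In a periodic Lorentz gas with strictly convex obstacles and finite horizon, the rescaled position of the particle converges to a Brownian motion (Bunimovich and Sinai \cite{BuSi81}). The proof rests on hyperbolicity. If the obstacles have flat faces, there is no hyperbolicity and the entropy is zero. Whether such a billiard can still diffuse normally is a long-standing question about the role of chaos in transport \cite{DeCo00}. Simulations suggest that some irrational polygonal tables do \cite{Sa05, SaLa06}; see also \cite[Open problem 11]{De14}. On the rigorous side, the periodic wind-tree model of Hardy and Weber \cite{HaWe80} has the anomalous diffusion rate $2/3$ in almost every direction (Delecroix, Hubert and Leli\`evre \cite{DHL14}). For periodic polyhedral obstacles whose size tends to zero, Lutsko and Marklof \cite{LuMa26} have found the kinetic limit.

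In the simplest flat billiards the displacement is an ergodic sum of a step function over a rotation. Following Huveneers \cite{Hu09}, Conze, Isola and Le Borgne \cite{CIL19} showed that such sums can be approximated by a Brownian motion along sparse sequences of times. They deduced a central limit theorem (CLT) along subsequences for the rectangular billiard in special directions. Sets of times of density one, with logarithmic variance, were obtained in \cite{CoLe22}. On the circle, the Denjoy-Koksma inequality rules out diffusion along all times. Randomizing the rotation leads to Cauchy laws \cite{Ke60, DoFa20}. The functions of Burton and Denker \cite{BuDe87} and Voln\'y \cite{Vo99} do satisfy the CLT over a rotation, but they are built for that purpose and are not step functions.

We show that normal diffusion does occur, and is typical, one step further: for a two-point extension of a rotation of $\T^2$. This gives the following analogue of the theorem of Bunimovich and Sinai (Theorem \ref{billiard} and Corollary \ref{liouville}).

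\smallskip
{\it There are $\Z^3$-periodic billiards in $\R^3$, with finitely many rectangular mirrors per cell, all parallel to the coordinate planes, such that for almost every direction the position $Q(t)$ satisfies: $T^{-1/2}Q(Tt)$ converges in distribution, as $T\to\infty$, to a non-degenerate three-dimensional Brownian motion.}
\smallskip

The table is fixed, and it is a typical member of an explicit finite-dimensional family. No subsequence of times is taken, and the result applies to the Liouville measure. We know of no earlier periodic billiard with flat walls for which normal diffusion has been proved in a typical direction. The model is a three-dimensional version of the barrier billiard of Zwanzig \cite{Zw83} and Hannay and McCraw \cite{HaMc90}, whose underlying skew product goes back to Veech \cite{Ve69}. Its planar version has no Brownian limit in a typical direction. Smooth systems of zero entropy with the classical CLT were constructed in \cite{DDKN22, DFK22, CoSt26}. They come from skew products in which a mixing action on the fibre supplies the randomness, whereas our fibre is finite.

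Section \ref{secMom} computes the second and fourth moments of the ergodic sums. Section \ref{secCLT} contains the invariance principle, the positivity of the variance and the application to the billiard. Higher moments are never estimated. In their place we use a criterion for a stationary process to be Gaussian, which is proved in the appendix, Section \ref{secApp}.

\vskip 6mm
{\bf Preliminaries}

We write $\T=\R/\Z$, $\|u\|$ for the distance from $u$ to $\Z$, and $[u]$ for the integer part. Let $\alpha$ be irrational, with partial quotients $a_n$ and denominators $q_n$. We use the following facts (see \cite{Kh97}):
\begin{equation}\label{cf}
\|q_n\alpha\|<\frac1{q_{n+1}},\qquad \|m\alpha\|>\frac1{2q_{n+1}}\quad\text{for }1\le |m|<q_{n+1}.
\end{equation}
Moreover, any $q_n$ consecutive points of an orbit of the rotation meet every half-open arc of length $2/q_n$.

Step functions on $\T$ are identified with their right-continuous versions. If $f$ takes the values $\pm1$, its cocycle over the rotation by $\alpha$ is $f_n(x)=\prod_{0\le j<n}f(x+j\alpha)$. It extends to $n\in\Z$ so that $f_{m+n}(x)=f_m(x)f_n(x+m\alpha)$.

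Put $\sq(t)=(-1)^{[t]}$ and
$$\chi(x,b)=\sq(x+b)\sq(x-b),\qquad \eta(x,b)=\sq(x+b)\sq(x-b-\alpha).$$
Both functions are 1-periodic in each variable, and $\chi(x,b)$ is the sign of $\|x\|-\|b\|$ when this number is not zero. By inspection, $\chi(x,b)\chi(x,b+\alpha)=\eta(x,b)\eta(x+\alpha,b)$. Hence the cocycle of $\chi$ in the variable $x$ satisfies
\begin{equation}\label{cob}
\chi_n(x,b)\,\chi_n(x,b+\alpha)=\eta(x,b)\,\eta(x+n\alpha,b),\qquad n\in\Z.
\end{equation}

\vskip 3mm
{\it Notation}

Let $r$ be an even integer. For $\beta,\gamma\in\T^r$ set
$$F(x)=\prod_{i=1}^r\chi(x,\beta_i),\qquad G(y)=\prod_{i=1}^r\chi(y,\gamma_i),\qquad \Psi(x,y)=F(x)G(y).$$
The function $\Psi$ is even in each variable. On $[0,\frac12]^2$ it is the checkerboard cut out by the lines $x=\|\beta_i\|$ and $y=\|\gamma_i\|$.

Given $\boldsymbol\alpha=(\alpha_1,\alpha_2)\in(0,\infty)^2$, we denote by $F_n$ and $G_n$ the cocycles of $F$ over $\alpha_1$ and of $G$ over $\alpha_2$. The {\it parameter} is $(\boldsymbol\alpha,\beta,\gamma)$, and ``a.e.'' refers to Lebesgue measure. For $w=(x,y)\in\T^2$ and $p\in\Z$, let
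$$Z_N^p(w)=\sum_{n=0}^{N-1}F_{n+p}(x)\,G_n(y),\qquad Z_N=Z_N^0.$$
Then $sZ_N(w)$ is the ergodic sum of the function $(w,s)\mapsto s$ over the map
$$T_\Psi(w,s)=(w+\boldsymbol\alpha,\ s\,\Psi(w))$$
of $\T^2\times\{\pm1\}$. The index $p$ records an extra rotation of the first coordinate alone:
\begin{equation}\label{shift}
Z_N^{p+\tau}(x,y)=F_\tau(x)\,Z_N^p(x+\tau\alpha_1,y).
\end{equation}
Finally, put
$$c(p,n)=\int_\T F_{n+p}\,\int_\T G_n,\qquad \Sigma(p)=\sum_{n\in\Z}c(p,n),\qquad \sigma^2=\Sigma(0).$$
The last series is the Green-Kubo formula. Convergence is proved below.

\vskip 3mm
{\it The aim}

We want to show that $sZ_{[Nt]}/\sqrt N$ converges to $\sigma\zeta(t)$, where $\zeta$ is a standard Wiener process and $\sigma>0$. We first prove that the moments of order two and four are asymptotically Gaussian, jointly for all the sums $Z^p_N$. By (\ref{shift}), any limit in distribution is a stationary process in $p$. This process inherits near returns to the identity from the circle rotation by $\alpha_1$. Together with the fourth moments, these returns force it to be Gaussian. Thus rigidity, which prevents diffusion over one rotation, yields the CLT once a second rotation is present.

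\section{\bf Moment estimates for the ergodic sums}\label{secMom}

\subsection{\bf Cancellation at a regular scale}
\

In this subsection and the next, $\alpha$ is a single irrational number. Let $S\ge4$ and $K\ge4$ be integers, and $L=K^S$. We call $j\ge0$ a {\it regular scale} for $\alpha$ if $q_{n+1}\le Kq_n$ whenever $[q_n,q_{n+1}]$ meets $[L^j,L^{j+1}]$.

\begin{lem}\label{regular}
Given $S$, let $K$ be large enough. For a.e. $\alpha$ and all large $J$, at most $J/S$ of the scales $j<J$ are irregular.
\end{lem}
\begin{proof}
If $q_n>Kq_{n-1}$, then $a_n\ge K$, and $[q_{n-1},q_n]$ meets at most $2+\log_L(a_n+1)$ of the intervals $[L^j,L^{j+1}]$. Only the indices $n\le 2J\log_2L+2$ matter for $j<J$. The function $(2+\log_L(a_1+1))1_{a_1\ge K}$ has integral $O(1/K)$ for the Gauss measure. By the ergodic theorem, the upper density of the irregular scales is a.e. $O(S\log K/K)$.
\end{proof}

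Put $\ell_j=4KL^{-j-1}$ and
$$B_j=\{u\in\T:\ \|u-m\alpha\|\le\ell_j\text{ for some }|m|\le3L^j\}.$$
Define $B_j^+$ in the same way with $2\ell_j$ in place of $\ell_j$. The intervals $[iL^{-j},(i+1)L^{-j})$ are said to be of generation $j$. Each has $L$ children of generation $j+1$. A regular scale $j$ has three properties.

\smallskip
(R1) If $L^j\le Y\le L^{j+1}$ and $1\le|m|\le Y$, then $\|m\alpha\|>1/(2KY)$.

(R2) For some $q\le L^{j+1}/2$, any $q$ consecutive points of an orbit meet every half-open arc of length $\ell_j$.

(R3) Let $I$ be of generation $j$ and let $I'$ be an arc of length at most $L^{-j-1}$. There are at most $C_0K^2$ children $I''$ of $I$ such that $I''+I'$ or $2I''$ meets $B_j^+$. The constant $C_0$ is absolute.
\smallskip

For (R1), apply (\ref{cf}) with $q_n\le Y<q_{n+1}\le KY$. For (R2), take the largest denominator $q\le L^{j+1}/2$; it exceeds $L^{j+1}/(2K)=2/\ell_j$. For (R3), note that by (R1) the points $m\alpha$, $|m|\le3L^j$, are $(12KL^j)^{-1}$-separated. So only $O(K)$ of them are within $2\ell_j$ of $I+I'$ or $2I$, and each of these accounts for $O(K)$ children.

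Let $1\le k\le4$, $\bx\in\T^k$ and $\bn\in\Z^{2k}$. We set
$$g(b)=\prod_{i=1}^{2k}\chi_{n_i}(x_{\lceil i/2\rceil},b),\qquad \rho=\rho_\alpha(\bx,\bn)=\int_\T g(b)\,db.$$
This quantity governs averages over the checkerboard since, for $\alpha_1=\alpha$,
\begin{equation}\label{average}
\int_{\T^r}\ \prod_{i=1}^{2k}F_{n_i}(x_{\lceil i/2\rceil})\,d\beta=\rho_\alpha(\bx,\bn)^r\ \ge0.
\end{equation}
The points $e_i=x_{\lceil i/2\rceil}+n_i\alpha$ are called the {\it endpoints}. We say that $e_i$ is {\it isolated at scale} $j$ if none of the numbers
\begin{equation}\label{forms}
2e_i,\qquad e_i+e_{i'},\qquad e_i-e_{i'}\qquad(i'\ne i)
\end{equation}
belongs to $B_j$. There are at most 15 of them.

The next proof compares the orbits on the two sides of an isolated discontinuity, a device familiar from \cite{Ve69, Ve75}.

\begin{lem}\label{cancel}
If there are $t$ regular scales at each of which some endpoint is isolated, then $|\rho|\le e^{-t/(4L)}$.
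\end{lem}
\begin{proof}
Let $\Theta(M)$ be the minimum of $\|\sum_m\mu_m\,g(\cdot+m\alpha)\|_\infty$ over the probability vectors $(\mu_m)_{0\le m<M}$. Then $|\rho|\le\Theta(M)\le1$ and $\Theta$ is non-increasing. Let $e_i$ be isolated at a regular scale $j$, and $M=L^j$. It suffices to prove that
\begin{equation}\label{gain}
\Theta(LM)\le\Big(1-\frac1{4L}\Big)\Theta(M).
\end{equation}

Each coordinate of $\bx$ occurs twice in $g$. So (\ref{cob}) gives
$$\Phi(b):=g(b)\,g(b+\alpha)=\prod_{i'=1}^{2k}\eta(e_{i'},b).$$
The jumps of $\Phi$ are the points $-e_{i'}$ and $e_{i'}-\alpha$, counted modulo 2. Let $z=-e_i$, $I^-=[z-\ell_j,z)$ and $I^+=[z,z+\ell_j)$. By isolation, no other point of this list is within $\ell_j$ of $z+m\alpha$ for $|m|\le2M$. By (R1), $\|m\alpha\|>1/(4KM)\ge\ell_j$ for $0<|m|\le 2M$. Therefore, for $b^\pm\in I^\pm$, the product $\Phi(b^++m\alpha)\Phi(b^-+m\alpha)$ is $-1$ for $m=0$ and $1$ for $0<|m|\le2M$. In other words,
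\begin{equation}\label{flip}
g(b^++m\alpha)\,g(b^-+m\alpha)\ \text{ has one sign for }-2M\le m\le0\text{ and the other for }0<m\le2M.
\end{equation}

Let $f$ be an average of translates of $g$ which realizes $\Theta(M)$, and let $\tilde f=\frac12(f+f(\cdot+2M\alpha))$. Let $M\le a<2M$. By (\ref{flip}) we can write
$$\tilde f(b^+-a\alpha)=\tfrac12(U+U'),\qquad \tilde f(b^--a\alpha)=\pm\tfrac12(U-U'),\qquad |U|,|U'|\le\Theta(M).$$
So one of these two values has modulus at most $\Theta(M)/2$.

Now take any $b\in\T$. By (R2) there are $n^\pm\in[2M,2M+q)$ with $b+n^\pm\alpha\in I^\pm$. The same choice of sign works for at least half of the values of $a$. Hence $|\tilde f(b+n\alpha)|\le\Theta(M)/2$ for at least $M/2$ integers $n\in[0,2M+q)$. The average of $\tilde f(\cdot+n\alpha)$ over this range is therefore bounded by $(1-\frac{M}{4(2M+q)})\Theta(M)$. It is an average of translates $g(\cdot+m\alpha)$ with $0\le m<5M+q\le LM$, and (\ref{gain}) follows.
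\end{proof}

\subsection{\bf Two bounds for the correlations}
\

The first bound gains a small power by averaging in $\alpha$. The second holds for fixed $\alpha$. It says that, when $r$ is large, hardly more configurations contribute than those whose endpoints match in pairs. We will apply one bound to each coordinate of $\T^2$.

\begin{prop}\label{decay}
There are absolute constants $\kappa\in(0,1)$ and $C$, and an a.e. finite measurable function $A_0(\alpha)$, with the following property. Fix $A\ge1$ and $\bn$. Let $(\alpha,\bx)$ be a random vector, with $\alpha$ in a given interval $I$ of length $1/A$. Suppose that, for some $i$, each of the variables (\ref{forms}) has a density at most $D$ on $\T$. Then
$$\E\big(|\rho_\alpha(\bx,\bn)|\,1_{A_0(\alpha)\le A}\big)\le C\,D\,A^{-\kappa}.$$
\end{prop}
\begin{proof}
Take $S=4$, a large absolute constant $K$, and $J=[\frac12\log_LA]$. By Lemma \ref{regular}, we can choose $A_0$ so that at most $J/4$ scales $j<J$ are irregular when $A\ge A_0(\alpha)$. If $e_i$ is isolated at $J/4$ or more regular scales, then $|\rho|\le e^{-J/(16L)}$ by Lemma \ref{cancel}. Otherwise one of the variables (\ref{forms}) lies in $\bigcap_{j\in\cJ}B_j(\alpha)$, for some set $\cJ\subset[0,J)$ of at least $J/30$ regular scales.

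Fix the variable and $\cJ$. Choose $\alpha^0\in I$ for which all the scales in $\cJ$ are regular; if there is none, the event is empty. Since $|\alpha-\alpha^0|\le L^{-2J}$, we have $B_j(\alpha)\subset B_j^+(\alpha^0)$ for $j<J$. By (R3) with $I'=\{0\}$, the set $\bigcap_{j\in\cJ}B_j^+(\alpha^0)$ has measure at most $(C_0K^2/L)^{J/30}$. This is at most $4^{-J}$ if $K$ is large. Summing over the choices, the second alternative has probability at most $15\,D\,2^{-J}$.
\end{proof}

\begin{prop}\label{count}
There are absolute constants $r_0$ and $C$, and an a.e. finite measurable function $A_1(\alpha)$, with the following property. Let $r\ge r_0$ and let $A\ge A_1(\alpha)$ be an integer. Let $X\subset\T^k$ be a cube of side $1/A$, and let $\mathcal B\subset\Z^{2k}$ be a box of side $A$, that is, a product of intervals of $A$ integers. Then
$$\sum_{\bn\in\mathcal B}\ \sup_{\bx\in X}\ \rho_\alpha(\bx,\bn)^r\le C\,A^{k+\kappa/2}.$$
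\end{prop}
\begin{proof}
This time fix $S\ge50/\kappa$, then $K$ large, and put $J=[\log_LA]$. Choose $A_1$ so that, when $A\ge A_1(\alpha)$, we have $J\ge1$ and at most $J/S$ scales $j<J$ are irregular. Let $r_0=32LS\log L$. If some endpoint is isolated at each of $J/S$ or more regular scales, then $\rho^r\le L^{-8J}$ by Lemma \ref{cancel}. Such values contribute at most $A^8L^{-8J}\le L^8$ to the sum.

It remains to count the $\bn$ such that, for some $\bx\in X$, no endpoint is isolated at any scale of a set $\cJ\subset[0,J)$ of at least $(1-2/S)J$ regular scales. Fix $\cJ$.

Let $j\in\cJ$, and consider a cube of generation $j$ in $\T^{2k}$. We count its children which contain a point $(e_i)$ with no isolated coordinate at scale $j$. For each $i$ choose one of the numbers (\ref{forms}) which lies in $B_j$; there are at most $15^8$ systems of choices. Join $i$ to $i'$ when the chosen number is $e_i\pm e_{i'}$. At most $k$ components of this graph have more than one vertex. In each of them there are $L$ possible children for the coordinate of a root. Going along a spanning tree, (R3) leaves at most $C_0K^2$ possibilities for each further vertex. A vertex which is alone in its component satisfies $2e_i\in B_j$, so it also has at most $C_0K^2$ possibilities. Thus the proportion of such children, among all $L^{2k}$, is at most $C_1K^{16}L^{-k}$, with $C_1$ absolute.

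Let $J'=1+\max\cJ\le J$. It follows that $(e_i)$ lies in a union of at most $L^{2kJ'}(C_1K^{16}L^{-k})^{|\cJ|}$ cubes of generation $J'$. For one such cube, each $n_i\alpha$ is confined to an arc of length $L^{-J'}+1/A\le2L^{-J'}$. By (R1) with $Y=L^{J'}$, this leaves at most $10KAL^{-J'}$ values of $n_i$. We sum over the at most $2^J$ sets $\cJ$ and assume $K\ge2C_1$. The number of $\bn$ is then at most
$$(10KA)^{2k}\,K^{17J}\,L^{-k(1-2/S)J}\le C\,A^{k+25/S}\le C\,A^{k+\kappa/2}.\qedhere$$
\end{proof}

\subsection{\bf The variance and the fourth moments}
\

From now on $r\ge r_0$ is even. For an integer $R\ge2$, let $\cD_R$ be the set of $\alpha\in[1/R,R]$ with $A_0(\alpha)\le R$ and $A_1(\alpha)\le R$. These sets exhaust almost all of $(0,\infty)$, so we may assume that $\alpha_1,\alpha_2\in\cD_R$. Constants may depend on $r$ and $R$. For fixed $\alpha_1\in\cD_R$, we denote by $\E_1$ the integral over $(\alpha_2,\beta,\gamma)\in\cD_R\times\T^{2r}$.

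We use the Rademacher-Menshov inequality in the following form. If $\E_1(\xi_i\xi_j)\ge0$ for all $i,j\le M$, then
\begin{equation}\label{RM}
\E_1\max_{m\le M}\Big(\sum_{i\le m}\xi_i\Big)^2\le(\log_24M)^2\ \E_1\Big(\sum_{i\le M}\xi_i\Big)^2 .
\end{equation}
Indeed, a partial sum is made of at most one dyadic block of each length. By positivity, the second moments of the blocks of a given length add up to at most the second moment of the whole sum.

\begin{prop}\label{variance}
For a.e. parameter and every $p$, the series $\sum_{n\ge0}c(p,n)$ and $\sum_{n<0}c(p,n)$ converge. Moreover, for $t,t'\ge0$ and $p,p'\in\Z$,
\begin{equation}\label{cov}
\frac1N\int_{\T^2}Z^p_{[Nt]}\,Z^{p'}_{[Nt']}\ \longrightarrow\ \min(t,t')\,\Sigma(p'-p).
\end{equation}
If $A$ is a power of 2, then uniformly in $p$,
\begin{equation}\label{tail}
\E_1\Big(\sum_{|n|\ge A}c(p,n)\Big)^2\le CA^{-\kappa/2}.
\end{equation}
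\end{prop}
\begin{proof}
We may assume $A\ge R$. Let $n,n'$ range over $\mathcal I=[A,2A)$ or $\mathcal I=(-2A,-A]$. By (\ref{average}), $\int c(p,n)c(p,n')\,d\beta\,d\gamma=\Gamma_1\Gamma_2\ge0$, where
$$\Gamma_1=\int_{\T^2}\rho_{\alpha_1}\big(\bx,(0,n+p,0,n'+p)\big)^r d\bx,\qquad
\Gamma_2=\int_{\T^2}\rho_{\alpha_2}\big(\bx,(0,n,0,n')\big)^r d\bx.$$
The integral $\Gamma_1$ does not change if we add $(m,m,m',m')$ to its integer vector, since this amounts to translating $\bx$. Averaging over $0\le m,m'<A$ and using Proposition \ref{count} with $k=2$, we get $\sum_{n,n'}\Gamma_1\le CA^{\kappa/2}$.

For $\Gamma_2$, take $\bx$ uniform and, independently, $\alpha_2$ uniform in an interval of length $1/A$. Then $e_1-e_2=-n\alpha_2$ has density at most 2, and the other variables (\ref{forms}) with $i=1$ are uniform. Proposition \ref{decay}, summed over such intervals, gives $\int_{\cD_R}\Gamma_2\,d\alpha_2\le CA^{-\kappa}$. Hence
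$$\E_1\Big(\sum_{n\in\mathcal I}c(p,n)\Big)^2\le CA^{-\kappa/2}.$$
Together with (\ref{RM}), this gives the convergence a.e. and (\ref{tail}).

By the cocycle relation, the integral in (\ref{cov}) equals $\sum_{n<[Nt]}\sum_{n'<[Nt']}c(p'-p,n'-n)$. Suppose for instance that $t\le t'$. The inner sums are bounded, and they are close to $\Sigma(p'-p)$ when $n$ and $[Nt']-n$ are large. This gives (\ref{cov}).
\end{proof}

For the billiard we need to follow several starting points together. For $\bl=(l_1,l_2)\in\Z^2$, put
$$\omega_\bl=\big(l_1\,\alpha_1/\alpha_2,\ l_2\,\alpha_2/\alpha_1\big)\in\T^2.$$

\begin{prop}\label{fourth}
For a.e. parameter, the following holds for all $\bl\in\Z^2$, all $\bp\in\Z^4$ and all positive rationals $t_1,\dots,t_4$. Write $Z_{(i)}=Z^{p_i}_{[Nt_i]}$ and $\Sigma_{ij}=\min(t_i,t_j)\Sigma(p_j-p_i)$. Then
$$\frac1{N^2}\int_{\T^2}(Z_{(1)}Z_{(2)})(w)\,(Z_{(3)}Z_{(4)})(w+\omega_\bl)\,dw\ \longrightarrow\ \Sigma_{12}\Sigma_{34}+1_{\bl=0}\,(\Sigma_{13}\Sigma_{24}+\Sigma_{14}\Sigma_{23}).$$
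\end{prop}
\begin{proof}
Fix $\bl$, $\bp$ and the $t_i$; constants may depend on them. Write $\omega_\bl=(\omega^1,\omega^2)$. Expanding the four sums, the integral becomes $\sum_{\bn\in E_N}\mm(\bn)$, with $E_N=\prod_i[0,[Nt_i])\subset\Z^4$ and $|\mm(\bn)|\le1$. By (\ref{average}), $\int\mm(\bn)\mm(\bn')\,d\beta\,d\gamma=\Gamma_1\Gamma_2\ge0$, where now
\begin{align*}
\Gamma_1&=\iint\rho_{\alpha_1}\big((x,x+\omega^1,x',x'+\omega^1),(\bn+\bp,\bn'+\bp)\big)^r\,dx\,dx',\\
\Gamma_2&=\iint\rho_{\alpha_2}\big((y,y+\omega^2,y',y'+\omega^2),(\bn,\bn')\big)^r\,dy\,dy'.
\end{align*}
The {\it width} of a pairing $\{i,j\},\{i',j'\}$ of $\{1,2,3,4\}$ is $\max(|n_i-n_j|,|n_{i'}-n_{j'}|)$. Let $\Delta(\bn)$ be the least of the three widths. For $2^{u-1}<N\le2^u$ we use the cutoff $H_u=2^{[\sqrt u]}=N^{o(1)}$.

\smallskip
a) {\it The terms with $\Delta(\bn)\ge H_u$.} Let $u$ be large and let $A\ge H_u$ be a power of 2. Let $\bn,\bn'$ range over $E_{2^u}\cap\{A\le\Delta<2A\}$. This set is covered by $O((2^u/A)^2)$ boxes of side $A$. Let $I$ be an interval of length $1/A$ which meets $\cD_R$. As $\alpha_2$ runs over $I$, the number $\omega^1$ moves by $O(1/A)$. So Proposition \ref{count} with $k=4$ gives
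$$\sum_{\bn,\bn'}\ \sup_{\alpha_2\in I}\Gamma_1\le C\,(2^u/A)^4A^{4+\kappa/2}=C\,2^{4u}A^{\kappa/2}.$$

Since $\Delta(\bn)\ge A$, either the smallest or the largest entry of $\bn$, say $n_i$, is at distance at least $A$ from the three others. Take $\alpha_2\in I$, $y$ and $y'$ uniform and independent. For $i'\le4$, $i'\neq i$, we have $e_i-e_{i'}=(n_i-n_{i'}+\theta)\alpha_2$ with $\theta\in\{0,\pm l_2/\alpha_1\}$. The slope is at least $A/2$ in modulus, so this variable has density at most 2. The other variables (\ref{forms}) are uniform. By Proposition \ref{decay}, $\int_{I\cap\cD_R}\Gamma_2\,d\alpha_2\le C|I|A^{-\kappa}$.

Summing over the intervals $I$, we obtain $\E_1(\sum_\bn\mm(\bn))^2\le C\,2^{4u}A^{-\kappa/2}$. We now sum over $A$ and apply (\ref{RM}), which is possible because $E_N$ increases with $N$:
$$\E_1\max_{2^{u-1}<N\le2^u}\Big(\frac1{N^2}\sum_{\bn\in E_N,\ \Delta(\bn)\ge H_u}\mm(\bn)\Big)^2\le C\,u^2H_u^{-\kappa/2}.$$
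The right side is summable in $u$. So these terms contribute $o(N^2)$ for a.e. parameter.

Only $O(NH_u^3)$ vectors $\bn$ have two pairings of width less than $H_u$. It remains to sum, separately for each pairing, over the $\bn$ for which its width is less than $H_u$.

\smallskip
b) {\it The pairing $\{1,2\},\{3,4\}$.} Write $\bn=(n,n+a,n',n'+a')$ with $|a|,|a'|<H_u$. Up to $O(NH_u^3)$ terms, the ranges are $0\le n<M=[N\min(t_1,t_2)]$ and $0\le n'<M'=[N\min(t_3,t_4)]$. By the cocycle relation,
$$\mm(\bn)=\int h(w+n\boldsymbol\alpha)\,h'(w+\omega_\bl+n'\boldsymbol\alpha)\,dw.$$
Here $h(x,y)=F_{p_1}(x)F_{p_2+a}(x)G_a(y)$ has integral $c(p_2-p_1,a)$, and $h'$ is defined likewise from $p_3,p_4,a'$.

The function $h$ is the product of a function of $x$ and a function of $y$, each with values $\pm1$ and $O(H_u)$ jumps. Hence $\sum_{|\mathbf k|>M^{1/4}}|\hat h(\mathbf k)|^2=O(H_u^2M^{-1/4})$. For a.e. $\boldsymbol\alpha$, the numbers $|\mathbf k|^3\|\mathbf k\cdot\boldsymbol\alpha\|$, $\mathbf k\ne0$, are bounded below. So Parseval's identity gives
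$$\Big\|\frac1M\sum_{n<M}h(\cdot+n\boldsymbol\alpha)-\int h\Big\|_2=O(H_uN^{-1/8}),$$
and the same holds for $h'$. The contribution of the pairing, divided by $N^2$, is therefore
$$\frac{MM'}{N^2}\sum_{|a|<H_u}c(p_2-p_1,a)\sum_{|a'|<H_u}c(p_4-p_3,a')+O(H_u^3N^{-1/8}),$$
which tends to $\Sigma_{12}\Sigma_{34}$. If $\bl=0$, the same argument applies to the two other pairings.

\smallskip
c) {\it The two other pairings when $\bl\ne0$.} There are $O(2^{2u}H_u^2)$ such $\bn$ in $E_{2^u}$. We discard the $O(2^{3u/2}H_u^2)$ of them with $|n_1-n_2|<2^{u/2}$. For the others we integrate in $\alpha_1$ as well.

Suppose $l_2\ne0$. Take $\alpha_2$ uniform in an interval of length $2^{-u/2}$, $\alpha_1$ uniform in $[1/R,R]$, and $y,y'$ uniform, all independent. Then $e_1-e_2$ has bounded density. So have $e_1-e_3$ and $e_1-e_4$, because $\omega^2=l_2\alpha_2/\alpha_1$ has bounded density given $\alpha_2$. The other variables (\ref{forms}) with $i=1$ are uniform. Proposition \ref{decay}, applied to $\Gamma_2$ with $\bn'=\bn$, gives
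$$\int_{\cD_R^2\times\T^{2r}}\mm(\bn)^2\le C\,2^{-\kappa u/2}.$$
If $l_2=0$, then $l_1\ne0$, and $\Gamma_1$ gives the same bound with the roles of $\alpha_1$ and $\alpha_2$ exchanged. The integral of $2^{-2u}\sum_\bn|\mm(\bn)|$ is thus $O(H_u^22^{-\kappa u/4})$, which is summable. So these terms contribute $o(N^2)$ for a.e. parameter.
\end{proof}

\section{\bf CLT for two-point extensions of rotations}\label{secCLT}

\subsection{\bf The invariance principle}
\

Processes indexed by the integers are interpolated linearly, and their convergence in distribution is understood in $C([0,\infty))$.

\begin{thm}\label{WIP}
Let $r\ge r_0$ be even. For a.e. $(\boldsymbol\alpha,\beta,\gamma)$, we have $\|Z_N\|_2^2/N\to\sigma^2$ with $0<\sigma^2<\infty$, and the ergodic sums over $T_\Psi$ satisfy
$$\big(N^{-1/2}\,s\,Z_{Nt}(w)\big)_{t\ge0}\ \longrightarrow\ (\sigma\zeta(t))_{t\ge0}$$
in distribution, when $(w,s)$ is uniform in $\T^2\times\{\pm1\}$.

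More generally, let $(s_\bl)_{\bl\in\Z^2}$ be independent fair signs, independent of $w$. Then the processes $N^{-1/2}s_\bl\,Z_{Nt}(w+\omega_\bl)$, $\bl\in\Z^2$, converge jointly to independent copies of $\sigma\zeta$.
\end{thm}

The inequality $\sigma>0$ is proved in Subsection \ref{secPos}. For the rest we need the near returns of the covariance $\Sigma$.

\begin{prop}\label{weak}
For a.e. parameter and every $\varepsilon>0$, there are $\lambda\in(1-\varepsilon,1)$ and even integers $\tau_k\to\infty$ such that
$$\Sigma(p+\tau_k)\to\lambda\,\Sigma(p)\qquad\text{for all }p\in\Z.$$
\end{prop}
\begin{proof}
Fix $\alpha_1\in\cD_R$ with unbounded partial quotients, and $\delta\in(0,\frac14)$. Let $q=q(k)$ run through a sequence of denominators of $\alpha_1$ with $q\|q\alpha_1\|\to0$. Write $q\alpha_1\equiv\theta$ modulo 1, with $|\theta|=\|q\alpha_1\|$, and put
$$j=\Big[\frac\delta{q|\theta|}\Big],\qquad\tau_k=2jq,\qquad\lambda_k=\int_\T F_{\tau_k}.$$
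The integers $\tau_k$ depend only on $\alpha_1$ and $\delta$, and $\|\tau_k\alpha_1\|\le2\delta/q\to0$.

The product $F_{\tau_k}(x+\alpha_1)F_{\tau_k}(x)=F(x)F(x+\tau_k\alpha_1)$ tends to 1 in $L^2$. So every Fourier coefficient of $F_{\tau_k}$ of non-zero index tends to 0, that is, $F_{\tau_k}-\lambda_k\to0$ weakly. For fixed $n$ it follows that
$$\int F_{\tau_k+n}=\int F_{\tau_k}(x)F_n(x+\tau_k\alpha_1)\,dx=\lambda_k\int F_n+o(1).$$
Since (\ref{tail}) is uniform in $p$, we get $\E_1(\Sigma(p+\tau_k)-\lambda_k\Sigma(p))^2\to0$ for each $p$. After passing to a subsequence, $\Sigma(p+\tau_k)-\lambda_k\Sigma(p)\to0$ for all $p$ and a.e. $(\alpha_2,\beta,\gamma)$.

It remains to locate $\lambda_k$. We have $F_{\tau_k}(x)=\prod_{0\le i<2j}F_q(x+i\theta)$. The jumps of $F_q$ are the $2rq$ points $\pm\beta_l-n\alpha_1$, $0\le n<q$. Grouping consecutive factors in pairs, we see that $\{F_{\tau_k}=-1\}$ has measure at most $2rqj|\theta|\le2r\delta$.

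Outside a set of $\beta$ of measure at most $16r\delta$, we have
$$\|\beta_1-b-n\alpha_1\|>2\delta/q\quad\text{for }|n|<q\text{ and }b\in\{-\beta_1,\pm\beta_2,\dots,\pm\beta_r\}.$$
Then, using also (\ref{cf}), each of the $q$ jumps $z=\beta_1-n\alpha_1$ is at distance more than $2\delta/q$ from all the other jumps. When $z$ lies between $x+(i-1)\theta$ and $x+i\theta$, with $i$ odd and $0<i<2j$, we have $F_{\tau_k}(x)=-1$. These sets of points $x$ are disjoint, and their total measure is $qj|\theta|\to\delta$. Hence $1-4r\delta\le\lambda_k\le1-\delta$ for such $\beta$ and large $k$.

By Fatou's lemma, outside a set of $\beta$ of measure at most $16r\delta$ this happens for infinitely many $k$. Along a further subsequence, $\lambda_k$ then converges to some $\lambda\in[1-4r\delta,1-\delta]$. We conclude by taking $\delta=2^{-m}$ and applying the Borel-Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{WIP}, except for $\sigma>0$]
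Fix a parameter for which Propositions \ref{variance}, \ref{fourth} and \ref{weak} hold. We have $\|Z_N\|_4^4\le CN^2$, and $|Z_{M+N}-Z_M|$ has the law of $|Z_N|$. Kolmogorov's criterion gives tightness.

To identify the limit, consider the countable family of centered variables
$$W_N(t,p,\bl)=N^{-1/2}\,s_\bl\,Z^p_{[Nt]}(w+\omega_\bl),\qquad t\in\Q_{>0},\ p\in\Z,\ \bl\in\Z^2.$$
A product of two or four of them has mean zero unless the indices $\bl$ match in pairs. So, by Propositions \ref{variance} and \ref{fourth}, their mixed moments of order two and four converge to those of the centered Gaussian family with covariance
\begin{equation}\label{limcov}
1_{\bl=\bl'}\,\min(t,t')\,\Sigma(p'-p).
\end{equation}

Let $W$ be a limit in distribution of a subsequence of $(W_N)$. The fourth moments are bounded, so $W$ is centered and has covariance (\ref{limcov}). By Fatou's lemma, every finite linear combination $X$ of its coordinates satisfies $\E X^4\le3(\E X^2)^2$.

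The law of $W_N$ is invariant under the shift $p\mapsto p+1$. Indeed, by (\ref{shift}) this shift amounts to translating $w$ and multiplying each $s_\bl$ by a sign which depends only on $w$. So the law of $W$ is invariant as well. By (\ref{limcov}) and Proposition \ref{weak}, the shift satisfies hypothesis (ii) of Theorem \ref{gauss}. That theorem shows that $W$ is Gaussian. Its law is therefore determined by (\ref{limcov}), and taking $p=0$ gives the result.
\end{proof}

\subsection{\bf Non-degeneracy of the variance}\label{secPos}
\

\begin{prop}
For a.e. parameter, $\sigma^2>0$.
\end{prop}
\begin{proof}
By (\ref{average}), $\int c(0,n)\,d\beta\,d\gamma\ge0$ for all $n$, and $c(0,0)=1$. By (\ref{tail}), for a.e. $\boldsymbol\alpha$ the dyadic partial sums of the series converge to $\sigma^2$ in $L^2(d\beta\,d\gamma)$. Hence $\int\sigma^2\,d\beta\,d\gamma\ge1$. Fix a typical $\boldsymbol\alpha$. Then the set
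$$\cZ=\{(\beta,\gamma)\in\T^{2r}:\sigma^2=0\}$$
does not have full measure. We show that it is invariant, up to null sets, under each translation $\beta_i\mapsto\beta_i+\alpha_1$. By symmetry it is then invariant under each $\gamma_i\mapsto\gamma_i+\alpha_2$. These translations generate a dense subgroup of $\T^{2r}$, so $\cZ$ is a null set.

Take a typical point $(\beta,\gamma)\in\cZ$. The $2r$ points of $P=\{\pm\beta_1,\dots,\pm\beta_r\}$ lie on distinct orbits of the rotation by $\alpha_1$. Propositions \ref{variance} and \ref{weak} hold at all the points of $(\beta+\alpha_1\Z^r)\times\{\gamma\}$.

For a real step function $h$ on $\T$, put $Vh=F\cdot h(\cdot+\alpha_1)$ and
$$Z_N[h](x,y)=\sum_{n=0}^{N-1}V^nh(x)\,G_n(y).$$
Let $\cN$ be the vector space of the $h$ with $\|Z_N[h]\|_2=o(\sqrt N)$. Since $Z_N[Vh](x,y)=F(x)Z_N[h](x+\alpha_1,y)$, we have $V\cN\subset\cN$.

For $b\in P$ and $m\ge1$, let $h_{b,m}=\prod_{0\le i<m}\eta(\cdot,b+i\alpha_1)$, where $\eta$ is defined with $\alpha=\alpha_1$. We mark with a prime the objects obtained by replacing the factor $\chi(\cdot,b)$ of $F$ by $\chi(\cdot,b+m\alpha_1)$. By (\ref{cob}), $F'_n=h_{b,m}\,V^nh_{b,m}$. Hence
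\begin{equation}\label{conj}
(Z')^p_N=h_{b,m}\ Z_N[V^ph_{b,m}].
\end{equation}
In particular, the new parameter is in $\cZ$ if and only if $h_{b,m}\in\cN$. By Poincar\'e recurrence, for each $b\in P$ there is thus $m(b)\ge1$ with $h_{b,m(b)}\in\cN$. Let $m^*=\max_bm(b)$.

Say that the points $b-n\alpha_1$, $b\in P$, have {\it level} $n$. The jumps of $h_{b,m}$ are the points of levels $0,\dots,m-1$ on the orbit of $-b$, and those of levels $-m,\dots,-1$ on the orbit of $b$. For $n\ge0$, the jumps of $F_n$ have levels $0,\dots,n-1$. So the jumps of $V^nh_{b,m}=F_n\cdot h_{b,m}(\cdot+n\alpha_1)$ have levels in $[-m,n+m-1]$. Exactly one of them has level $n+m-1$, and it lies on the orbit of $-b$. Looking at the jumps of highest level, we see that the functions $V^nh_{b,m(b)}$, $b\in P$, $n\ge0$, are linearly independent. They all belong to $\cN$.

Let $M=4rm^*$, and let $\mathcal E$ be the space of step functions whose jumps have levels in $[-m^*,M]$. Its dimension is $2r(M+m^*+1)$. It contains the $2r(M-m^*+1)$ functions $V^nh_{b,m(b)}$ with $0\le n\le M-m^*$. So $\cN\cap\mathcal E$ has codimension at most $M$ in $\mathcal E$.

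Now let $h=h_{\beta_i,1}$. The $M+1$ functions $h,Vh,\dots,V^Mh$ belong to $\mathcal E$. Hence $\Pi(V)h\in\cN$ for some non-zero real polynomial $\Pi$. By (\ref{cov}), the sequence $\Sigma'$ is positive definite, so it is the sequence of Fourier coefficients of a finite positive measure $\nu$ on the unit circle. By (\ref{conj}) and (\ref{cov}), $\int|\Pi|^2d\nu=0$. Thus $\nu$ has finite support.

On the other hand, Proposition \ref{weak} says that $z^{\tau_k}\to\lambda$ weakly in $L^2(\nu)$ for some $\lambda\in(0,1)$. This is impossible if $\nu$ has an atom. Hence $\nu=0$, which means that the parameter obtained by $\beta_i\mapsto\beta_i+\alpha_1$ belongs to $\cZ$.
\end{proof}

This completes the proof of Theorem \ref{WIP}.

\subsection{\bf Application to a periodic billiard in space}
\

{\it Description of the model}

For $\xi\in\R^3$, let $\hat\xi_i\in\R^2$ be obtained by deleting the coordinate $\xi_i$. We place two-sided mirrors on the set
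$$\mathcal M=\bigcup_{i=1}^3\ \big\{\xi\in\R^3:\ \xi_i\in\tfrac12\Z,\ \Psi(\hat\xi_i)=-1\big\}.$$
Space is thus divided into cubic rooms of side $\frac12$, and adjacent rooms are mirror images of each other. Every wall is a checkerboard of $(r+1)^2$ rectangles, which are alternately windows and mirrors. The table is $\Z^3$-periodic and depends only on $(\beta,\gamma)$.

A point particle moves freely, goes through the windows and is reflected by the mirrors. We denote its position by $Q(t)$, and we discard the null set of trajectories which meet an edge. The absolute values of the three components of the velocity are conserved. For $v\in(0,\infty)^3$, let $\mu_v$ be the law under which $Q(0)$ is uniform in $[0,1)^3$ and the initial velocity is chosen independently and uniformly among $(\pm v_1,\pm v_2,\pm v_3)$. Modulo $\Z^3$, these are the invariant measures of the directional flows. The Liouville measure is their average over the unit vectors $v$.

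\vskip 3mm
{\it Reduction to rotations}

Consider the trajectory which starts at $\xi$ with velocity $v$. Since $-a\equiv a$ modulo 1 for $a\in\frac12\Z$, we have at all times
$$\dot Q_i(t)=s_i(t)\,v_i,\qquad Q_i(t)\equiv s_i(t)(\xi_i+tv_i)\pmod 1,$$
with $s_i(t)=\pm1$. As $\Psi$ is even in each variable, $s_i$ changes exactly when the straight line $\xi+tv$ crosses a mirror orthogonal to the $i$-th axis. In particular, modulo $\Z^3$ the directional flow is an eight-point extension of a linear flow on $\T^3$, and its entropy is zero.

Put
$$\boldsymbol\alpha^{(i)}=\frac{\hat v_i}{2v_i},\qquad \pi_i\xi=\hat\xi_i-\frac{\xi_i}{v_i}\,\hat v_i\ \in\T^2.$$
The line meets the plane where the $i$-th coordinate equals $n/2$ at the point $\pi_i\xi+n\boldsymbol\alpha^{(i)}$. Therefore
\begin{equation}\label{red}
Q_i(t)-\xi_i=\pm\tfrac12\,Z^{(i)}_{[2v_it]}(\pi_i\xi)+O(1),
\end{equation}
where $Z^{(i)}$ is the sum $Z$ for the rotation $\boldsymbol\alpha^{(i)}$. The sign does not depend on $t$, and the error is uniform for $t\ge0$ and bounded $\xi$. If $\xi$ is uniform in a unit cube, then $\pi_i\xi$ is uniform in $\T^2$.

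\begin{thm}\label{billiard}
Let $r\ge r_0$ be even. For a.e. $(\beta,\gamma)\in\T^{2r}$ and a.e. direction $v$, the numbers $d_i(v)\geq 0$ given by
$$d_i(v)^2=\tfrac12\,v_i\ \sigma^2(\boldsymbol\alpha^{(i)},\beta,\gamma),\qquad i=1,2,3,$$
are finite and positive. Under $\mu_v$, as $T\to\infty$,
$$\big(T^{-1/2}Q(Tt)\big)_{t\ge0}\ \longrightarrow\ \big(d_1\zeta_1(t),\,d_2\zeta_2(t),\,d_3\zeta_3(t)\big)_{t\ge0}$$
in distribution, where $\zeta_1,\zeta_2,\zeta_3$ are independent standard Wiener processes. Moreover, $T^{-1}\int|Q(T)|^2d\mu_v\to d_1^2+d_2^2+d_3^2$.
\end{thm}
\begin{proof}
Each map $v\mapsto\boldsymbol\alpha^{(i)}$ is a smooth chart on the set of directions. So we may assume that Theorem \ref{WIP} and Propositions \ref{variance} and \ref{weak} hold for the three rotations.

Let $Y_i(\xi)$ be the path $t\mapsto T^{-1/2}(Q_i(Tt)-\xi_i)$ for the initial condition $(\xi,v)$. It depends on $T$ and on $\xi\in\T^3$. The table is symmetric in the coordinate planes. So, under $\mu_v$, the rescaled displacement has the law of $(s_iY_i(\xi))_{i\le3}$, with $\xi$ uniform and independent fair signs $s_i$. By (\ref{red}) and Theorem \ref{WIP}, each coordinate converges to $d_i\zeta_i$, and the mean square displacement behaves as stated.

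It remains to prove asymptotic independence. Averaging over the signs replaces test functions by their even parts. So let $\phi_i$ be an even bounded Lipschitz function of finitely many values of a path. Put $f_i=\phi_i(Y_i)$ and $\bar f_i=\E\,\phi_i(d_i\zeta_i)$. We have to show that
\begin{equation}\label{indep}
\int_{\T^3}f_1f_2f_3\ \longrightarrow\ \bar f_1\bar f_2\bar f_3.
\end{equation}

Let $u\in\R^3$, and let $f$ be a function on $\T^3$ which depends on $T$ and is uniformly bounded. We say that $f$ is {\it $u$-rigid} if, for every $\varepsilon>0$, infinitely many integers $p$ satisfy $\limsup_T\|f(\cdot+pu)-f\|_2\le\varepsilon$. We say that $f$ is {\it $u$-white} if $\Cov(f,f(\cdot+pu))\to0$ for every integer $p\ne0$. Then
\begin{equation}\label{disj}
\Cov(f,h)\to0\quad\text{if $f$ is $u$-rigid and $h$ is $u$-white.}
\end{equation}
Indeed, take distinct integers $p_1,\dots,p_n$ as in the first definition. For large $T$,
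\begin{align*}
\Cov(f,h)&=\frac1n\sum_j\Cov\big(f(\cdot+p_ju),h(\cdot+p_ju)\big)\\
&=\Cov\Big(f,\frac1n\sum_jh(\cdot+p_ju)\Big)+O(\varepsilon)=O(n^{-1/2}+\varepsilon).
\end{align*}

We use the vectors $u_2=(v_1/v_2,0,0)$ and $u_3=(v_1/v_3,0,0)$. For $i=2,3$ we have $\pi_iu_i=(2\alpha_1^{(i)},0)$. By (\ref{cov}),
$$N^{-1}\|Z^\tau_{[Nt]}-Z_{[Nt]}\|_2^2\ \longrightarrow\ 2t\,(\Sigma(0)-\Sigma(\tau)).$$
By Proposition \ref{weak}, this limit is arbitrarily small for infinitely many even $\tau$. In view of (\ref{shift}), (\ref{red}) and the evenness of $\phi_i$, it follows that $f_2$ is $u_2$-rigid and $f_3$ is $u_3$-rigid.

Next, let $\omega^{(i)}_\bl$ be the points $\omega_\bl$ associated with $\boldsymbol\alpha^{(i)}$. In $\T^2$ we have
\begin{gather*}
\pi_1u_2=(0,-v_3/v_2)=\omega^{(1)}_{(0,-1)},\qquad \pi_1u_3=(-v_2/v_3,0)=\omega^{(1)}_{(-1,0)},\\
\pi_2u_3=(v_1/v_3,0)=\omega^{(2)}_{(1,0)}.
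\end{gather*}
By the second part of Theorem \ref{WIP}, the functions $f_1(\cdot+mu_2+nu_3)$, $(m,n)\in\Z^2$, are asymptotically independent. So are the functions $f_2(\cdot+nu_3)$, $n\in\Z$.

Fix $p\ne0$. Then $f_1$ and $f_1\cdot f_1(\cdot+pu_3)$ are $u_2$-white, while $f_2$ and $f_2\cdot f_2(\cdot+pu_3)$ are $u_2$-rigid. By (\ref{disj}),
$$\int f_1f_2\to\bar f_1\bar f_2,\qquad\int(f_1f_2)\cdot(f_1f_2)(\cdot+pu_3)\to\bar f_1^{\,2}\bar f_2^{\,2}.$$
Thus $f_1f_2$ is $u_3$-white. Since $f_3$ is $u_3$-rigid, (\ref{disj}) gives (\ref{indep}).
\end{proof}

Integrating over the directions, we obtain:

\begin{cor}\label{liouville}
For almost every table as above, under the Liouville measure, the process $(Q_i(Tt)/(d_i(v)\sqrt T))_{i\le3}$ converges in distribution to a standard Brownian motion in $\R^3$, independent of the conserved vector $v$.
\end{cor}

{\it Remarks}: 1) If the walls orthogonal to the first two axes are replaced by full mirrors, the motion of $Q_3$ does not change. So the result also gives normal diffusion, in almost every direction, in a square channel with periodic checkerboard baffles.

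2) The planar version of the model has no Brownian limit. There the displacement is $\sum_{n<N}F_n(x)$, over a circle rotation. Let $q$ be a denominator of $\alpha$. Outside a set of $x$ of measure $O(q\|q\alpha\|)$, the first $4q$ values $F(x+n\alpha)$ are $q$-periodic, and the displacement at time $4q$ is exactly twice the displacement at time $2q$. For a.e. $\alpha$ we have $\liminf q\|q\alpha\|=0$, so no normalization leads to a non-degenerate Brownian motion.

3) The constant $r_0$ given by the proof is very large, and we obtain no rate of convergence. We do not know whether Theorem \ref{billiard} holds for small $r$, for instance with a single rectangular mirror on each wall.

\section{\bf Appendix}\label{secApp}

\subsection{\bf A fourth moment criterion for rigid processes}
\

The following statement is related to two classical results. By the theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{FoSt68}, an ergodic stationary process whose spectral measure is continuous and carried by a Kronecker set is Gaussian. By the theorem of Nualart and Peccati \cite{NuPe05}, the fourth moment controls convergence to the normal law in a fixed Wiener chaos. Hypothesis (ii) is a form of the weak limit property used by Stepin \cite{St87}. The last step of the proof is Stein's method for a pair of equally distributed variables, as in \cite{Ro08}; see \cite{NoZh19} for the use of such pairs in fourth moment theorems.

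\begin{thm}\label{gauss}
Let $U$ be the Koopman operator of an invertible probability preserving map. Let $\mathcal H$ be a vector space of centered real random variables in $L^2$, with $U\mathcal H=\mathcal H$. Assume that:

(i) $\E X^4\le3(\E X^2)^2$ for all $X\in\mathcal H$;

(ii) for values $\lambda<1$ arbitrarily close to 1, there is a sequence $(\tau_k)$ such that $\E(X'\,U^{\tau_k}X)\to\lambda\,\E(X'X)$ for all $X,X'\in\mathcal H$.

Then every $X\in\mathcal H$ is Gaussian.
\end{thm}

\begin{lem}\label{squares}
Assume (i). If $Y_k\in\mathcal H$ and $Y_k\to0$ weakly in $L^2$, then $Y_k^2-\E Y_k^2\to0$ weakly in $L^2$.
\end{lem}
\begin{proof}
Apply (i) to $\sum_{k\le n}g_kY_k$, and average over independent standard Gaussian coefficients $g_k$. We get
$$3\,\E\Big(\sum_{k\le n}Y_k^2\Big)^2\le3\Big(\sum_{k\le n}\E Y_k^2\Big)^2+6\sum_{k,l\le n}(\E Y_kY_l)^2,$$
that is,
\begin{equation}\label{varsq}
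\Var\Big(\sum_{k\le n}Y_k^2\Big)\le2\sum_{k,l\le n}(\E Y_kY_l)^2.
\end{equation}
By (i), the sequence $Y_k^2-\E Y_k^2$ is bounded in $L^2$. Consider a weakly convergent subsequence. After thinning and relabelling, we may assume that $|\E Y_kY_l|\le1/l$ for $k<l$. The right side of (\ref{varsq}) is then $O(n)$. So the Ces\`aro means of the subsequence tend to 0 in norm, and its weak limit is 0.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Let $\E X^2=1$ and $\varphi(t)=\E\,e^{itX}$. Fix $t$. Take $\lambda=1-\delta$ and $(\tau_k)$ as in (ii), and put
$$Y_k=U^{\tau_k}X-\lambda X,\qquad D_k=U^{\tau_k}X-X=Y_k-\delta X.$$
The sequence $(Y_k)$ is bounded, lies in $\mathcal H$, and is asymptotically orthogonal to each element of $\mathcal H$. So it tends to 0 weakly in $L^2$. Moreover $\E Y_k^2\to1-\lambda^2=2\delta-\delta^2$ and $\E D_k^2\to2\delta$. By (i), $\limsup_k\E|D_k|^3=O(\delta^{3/2})$.

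Since $X+D_k$ has the same law as $X$,
$$0=\E\big(e^{itX}(e^{itD_k}-1)\big)=it\,\E(e^{itX}D_k)-\frac{t^2}2\,\E(e^{itX}D_k^2)+O(\E|D_k|^3).$$
As $k\to\infty$, we have $\E(e^{itX}D_k)\to-\delta\,\E(Xe^{itX})=i\delta\varphi'(t)$. By Lemma \ref{squares},
$$\E(e^{itX}D_k^2)\to(2\delta-\delta^2)\varphi(t)+\delta^2\,\E(X^2e^{itX}).$$
Hence $\delta\,t\,(\varphi'(t)+t\varphi(t))=O(\delta^{3/2})$. Letting $\delta\to0$ gives $\varphi'(t)=-t\varphi(t)$, and so $\varphi(t)=e^{-t^2/2}$.
\end{proof}

\end{document}
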